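\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\RR}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\ep}{\epsilon}
\newcommand{\D}{\mathbf D}
\newcommand{\G}{\Gamma}
\newcommand{\nt}{\nabla^\top}
\newcommand{\CA}{\mathcal A}
\newcommand{\CB}{\mathcal B}
\newcommand{\CH}{\mathcal H}
\newcommand{\CK}{\mathcal K}
\newcommand{\CM}{\mathcal M}
\newcommand{\CN}{\mathcal N}
\newcommand{\CP}{\mathcal P}
\newcommand{\CV}{\mathcal V}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Uniform estimates for the free boundary Euler equation]{Uniform low regularity estimates and the zero surface tension limit for the free boundary Euler equation}
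\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the free boundary Euler equation with surface tension $\ep^2$ and arbitrary vorticity is well posed in the sense of Hadamard, with velocity in $H^s$, for every real $s>\frac n2+1$. Under the Rayleigh--Taylor sign condition the time of existence and the estimates are uniform in $\ep\in[0,1]$. As $\ep\to0$ the solutions converge strongly in $H^s$, with an explicit rate in $L^2$, for as long as the limit exists and satisfies the sign condition. Without this condition the solutions exist for a time of order $\sqrt\ep$. Near every state at which it fails, uniform estimates break down in a time of that order.
\end{abstract}
\maketitle

\section{Introduction}

We consider an ideal incompressible fluid surrounded by vacuum. It fills a bounded connected domain $\Omega_t\subset\RR^n$, $n\ge2$, and its velocity and pressure solve
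\begin{equation}\tag{E}
\D_tv=-\nabla p,\qquad \nabla\cdot v=0\qquad\text{in }\Omega_t,
\end{equation}
where $\D_t=\p_t+\nabla_v$. On the surface $\G_t=\p\Omega_t$, with outward normal $N$ and mean curvature $\kappa$, we require that
\begin{equation}\tag{BC}
\G_t\text{ moves with normal velocity }v\cdot N,\qquad p=\ep^2\kappa,\qquad 0\le\ep\le1 .
\end{equation}
Thus $p=p_{v,v}+\ep^2\kappa_\CH$, where $\kappa_\CH$ is the harmonic extension of $\kappa$ and $p_{v,v}$ solves $-\Delta p_{v,v}=\tr(Dv)^2$ with zero boundary values. The Rayleigh--Taylor sign condition is
\begin{equation}\tag{RT}
a:=-\nabla_Np_{v,v}>0\qquad\text{on }\G_t .
\end{equation}

For $\ep=0$, well-posedness for large irrotational data is due to S.~Wu \cite{Wu}. With vorticity, D.~Christodoulou and H.~Lindblad \cite{CL} found a priori estimates under (RT), and H.~Lindblad \cite{Li} constructed solutions. The range $s>\frac n2+1$ was reached by C.~Wang, Z.~Zhang, W.~Zhao and Y.~Zheng \cite{WZZZ} for graphs. M.~Ifrim, B.~Pineau, D.~Tataru and M.~Taylor \cite{IPTT} reached it for bounded domains and proved continuous dependence. By the work of J.~Bourgain and D.~Li \cite{BL}, the endpoint $s=\frac n2+1$ fails already for the Euler equation in $\RR^2$ and $\RR^3$. D.~Ebin \cite{Eb} proved ill-posedness at a rotating disk, where (RT) is violated; see also C.~Hao \cite{Hao}. Both \cite{IPTT} and \cite{Hao} leave the general necessity of a sign condition open.

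For fixed $\ep>0$, T.~Alazard, N.~Burq and C.~Zuily \cite{ABZ} treated irrotational flows below a graph in the range corresponding to $s>\frac n2+1$. Rotational solutions were constructed at higher regularity by B.~Schweizer \cite{Sc}, D.~Coutand and S.~Shkoller \cite{CS}, and J.~Shatah and C.~Zeng \cite{SZ2}. The last of these works covers $s=\frac32k>\frac n2+1$ with $k$ an integer. In dimension three, M.~Disconzi, I.~Kukavica and A.~Tuffaha \cite{DKT} obtained a priori estimates for $\frac52<s<3$. Their bounds depend on $\ep$ and require an additional $H^{5/2}$ bound on the initial normal velocity at the boundary.

The limit $\ep\to0$ was studied for irrotational flows by D.~Ambrose and N.~Masmoudi \cite{AM} and by M.~Ming and Z.~Zhang \cite{MZ}. Our starting point is the paper of J.~Shatah and C.~Zeng \cite{SZ1}, which allows vorticity. It gives estimates uniform in $\ep$ under (RT) for $s=3k>\frac n2+1$, and weak convergence of a subsequence on a short time interval. S.~Liu and Z.~Xin \cite{LX} obtained a uniform theory for $s=\frac32k$ in the wider setting of magnetohydrodynamics.

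We measure a solution by the norms of $v$ and $\G$ in $H^s$, together with $\ep$ times the norm of $\G$ in $H^{s+1}$. For all $n\ge2$ and \emph{all real} $s>\frac n2+1$ we prove the following.
\begin{enumerate}
\item[1)] The problem is locally well posed for $\ep>0$, on a time interval of length at least $c\sqrt\ep$. Under (RT) the time and the bounds are independent of $\ep\in[0,1]$ (Theorem~\ref{T:main}).
\item[2)] The solution depends continuously on the data and on $\ep$ in the top norm. In particular the zero surface tension limit holds strongly, without passing to a subsequence, on every compact interval on which the limit exists and satisfies (RT) (Theorem~\ref{T:limit}).
\item[3)] The rate of convergence in $L^2$ is $\ep^{\min\{2,4s/5\}}$ (Theorem~\ref{T:rate}). If $s\ge\frac52$, which is automatic for $n\ge3$, this is the optimal rate $\ep^2$.
\item[4)] Near every state with $\min a\le0$, uniform bounds fail in time $O(\sqrt\ep)$ (Theorem~\ref{T:nec}). So (RT) is necessary and sufficient for estimates that are uniform in $\ep$ near a given state.
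\end{enumerate}
The range of $s$ is that of the Euler equation without boundary. We do not prove ill-posedness of the free boundary problem for $s\le\frac n2+1$.

As in \cite{SZ1}, we estimate the mean curvature and the vorticity. The curvature solves $\D_t^2\kappa+L\kappa=R$, where $L$ is essentially $(a-\ep^2\Delta_\G)\CN$ and $\CN$ is the Dirichlet--Neumann operator. The new step is to build the energy from an $\ep$-dependent spectral function of $L$ itself. Slowly varying weights then give compactness in the top norm; this device goes back to \cite{Tao,KT} and is used, in the form of frequency envelopes, in \cite{IPTT}. The functional behind 3) is a variant of the distance functional of \cite{IPTT}. Besides elliptic estimates, we quote two results: existence at high regularity for fixed $\ep>0$ \cite{SZ2}, and uniqueness for $\ep=0$ \cite{IPTT}.

Section~\ref{S:2} describes the phase space and motivates the energy. Section~\ref{S:3} contains the computations on the moving boundary. The main theorems are stated and proved in Section~\ref{S:4}. Section~\ref{S:5} shows that the sign condition and the rate are sharp. Basic estimates are collected in Section~\ref{S:6}.

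\subsection*{Notations}
We write $\|\cdot\|_r$ and $|\cdot|_r$ for the norms of $H^r(\Omega)$ and $H^r(\G)$. For $r<0$, $H^r(\Omega)$ is the dual of $H^{-r}(\Omega)$. The tangential gradient is $\nt$, and $\Pi=\nt N$, $\kappa=\tr\Pi$. The harmonic extension of $f$ is $f_\CH=\CH f$, and $\CN f=\nabla_Nf_\CH$. The inverse Laplacian with zero Dirichlet data is $\Delta^{-1}$, and $\CB=\nabla_N\Delta^{-1}$. Hence
\begin{equation}\label{E:normal}
\nabla_Nu=\CN(u|_\G)+\CB\Delta u
\end{equation}
for functions $u$ on $\Omega$. Throughout,
\[
s>\tfrac n2+1,\qquad \gamma=\tfrac14\min\{s-\tfrac n2-1,1\},\qquad\delta=\tfrac\gamma2 .
\]
Unless stated otherwise, constants depend only on $s$ and on the chart and the number $M$ introduced below. They do not depend on $\ep$ or on the weight $m$.

\section{The geometry behind the energy}\label{S:2}

\subsection{The phase space}
Let $\Omega_*$ be a smooth bounded connected domain with boundary $\G_*$, and let $\nu$ be a smooth outward transversal vector field. Fix $z_*>0$ such that $(y,z)\mapsto y+z\nu(y)$ embeds $\G_*\times[-2z_*,2z_*]$. Take $\tau_*>0$ and a cutoff $\chi$ supported in $(-z_*,z_*)$, equal to $1$ near $0$. For a function $h$ on $\G_*$ define, as in \cite{La},
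\[
(\CP h)(y+z\nu(y))=\chi(z)\big(e^{\tau_*z\sqrt{1-\Delta_{\G_*}}}h\big)(y)\,\nu(y),\qquad \Phi_h=\mathrm{id}+\CP h\quad\text{on }\Omega_* .
\]
The operator $\CP$ maps $H^r(\G_*)$ to $H^{r+\frac12}(\Omega_*)$ for $r\ge-\frac12$. Let $\mathcal O\subset H^{\frac n2+1}(\G_*)$ be the open set of $h$ such that $|h|<z_*$ and $\Phi_h$ is a $C^1$ embedding of $\overline\Omega_*$. We call these data a \emph{chart}. Every domain with $H^s$ boundary equals $\Phi_h(\Omega_*)$ in some chart: take $\G_*$ close to its boundary in $C^1$, and then take $\tau_*$ small. Norms on $\Omega=\Phi_h(\Omega_*)$ and on $\G$ are defined by pulling back with $\Phi_h$.

\begin{defi}
A \emph{state} consists of $\ep\in[0,1]$, $h\in\mathcal O$ and a divergence free field $v$ on $\Omega$ with
\[
U=(h,\ep h,v\circ\Phi_h)\in X^s:=H^s(\G_*)\times H^{s+1}(\G_*)\times H^s(\Omega_*).
\]
We denote by $\Lambda^s(M)$ the set of states for which $\|U\|_s\le M$ and $h$ has distance at least $1/M$ in $H^{\frac n2+1}$ from the complement of $\mathcal O$.
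\end{defi}

States converge if $\ep_k\to\ep$ and $U_k\to U$ in $X^s$. By the usual continuity and tame estimates for composition, this notion does not depend on the chart. A \emph{solution} is a continuous curve of states satisfying (E) and (BC); charts may be changed along the way. It is \emph{regular} if it is continuous in $X^\sigma$ for some $\sigma\ge n+10$.

A \emph{weight} is a sequence with $m_0=1$ and $1\le m_{j+1}/m_j\le2^\delta$. With $P_j$ the Littlewood--Paley projections, set
\[
|f|_{r,m}^2=\sum_{j\ge0}m_j^24^{jr}|P_jf|_0^2 .
\]
This defines $H^r_m$ on $\G_*$ and on $\RR^n$, and by restriction on $\Omega_*$. We define $X^s_m$ and $\|U\|_{s,m}$ accordingly. Note that $H^{r+\delta}\subset H^r_m\subset H^r$.

\subsection{Linearization}
This subsection is motivation only. At frequency $\xi$ the curvature oscillates according to
\[
\D_t^2\kappa+(a+\ep^2|\xi|^2)|\xi|\,\kappa\approx0 .
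\]
The operator here changes from first to third order at $|\xi|\sim1/\ep$. The energy in \cite{SZ1} uses integer powers of the third order part, which explains the exponents $3k$. A fractional power of $\CN$ or $\Delta_\G$ would have to be commuted with the third order part with a gain of $\frac32$ derivatives, and this is delicate on a rough surface.

A function $\phi(L)$ of the full operator commutes with it exactly. We choose $\phi$ so that $\phi(|\xi|+\ep^2|\xi|^3)$ is the desired Sobolev weight. It then remains to show that the spectral decomposition of $L$ behaves like a Littlewood--Paley decomposition, and that it varies in time at a bounded rate.

\section{The geometry of evolving domains}\label{S:3}

In this section $U$ is a regular solution with values in $\Lambda^s(M)$. By Lemmas~\ref{L:prod} and~\ref{L:ell},
\begin{equation}\label{E:basic}
|N|_{s-1}+|a|_{s-1}+|\Pi|_{s-2}+\ep|\Pi|_{s-1}+|Dv|_{s-\frac32}+\|p_{v,v}\|_{s+\frac12}+\|N_\CH\|_{s-\frac12}\le C .
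\end{equation}
The condition $s>\frac n2+1$ gives the product rules
\begin{equation}\label{E:prods}
\begin{gathered}
H^{s-2}\cdot H^{s-2}\subset H^{s-\frac52+\gamma}\quad\text{on }\G,\\
H^{s-\frac32}\cdot H^{s-\frac32}\subset H^{s-2+\gamma},\qquad H^{s-\frac32}\cdot H^{s-\frac52}\subset H^{s-3+\gamma}\quad\text{on }\Omega .
\end{gathered}
\end{equation}
Moreover $H^{s-\frac32}(\G)$ and $H^{s-1}(\Omega)$ are algebras. Weighted bounds for linear operators follow from unweighted ones by Lemma~\ref{L:int}, and we use this without further comment.

\subsection{Material derivative}
We use the following identities from \cite[Section 3.1]{SZ1}, where $\theta=\nt\cdot v$ and $B_{ij}=-\nt_iv_j+N_iN_k\nt_jv_k$:
\begin{gather}
\D_tN_i=-N_k\nt_iv_k,\qquad \D_t\,dS=\theta\,dS,\qquad[\D_t,\nt_i]=B_{ij}\nt_j,\label{E:dt}\\
[\D_t,\Delta^{-1}]g=\Delta^{-1}(2Dv\cdot D^2+\Delta v\cdot\nabla)\Delta^{-1}g,\label{E:dtD}\\
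[\D_t,\CN]f=\CB(2Dv\cdot D^2f_\CH+\Delta v\cdot\nabla f_\CH)-\nabla f_\CH\cdot\nabla_Nv-\nabla_{\nt f}v\cdot N.\label{E:dtN}
\end{gather}

\begin{lemma}\label{L:dt}
We have $|[\D_t,\CN]f|_{s-\frac32}\le C|f|_{s-\frac12}$. Moreover $\D_tp_{v,v}=\pi_1+\ep\pi_2$ and $\D_ta=a_1+\ep a_2$, where $\pi_1,\pi_2$ vanish on $\G$ and
\[
\|\pi_1\|_s+\|\pi_2\|_{s-\frac12}+|a_1|_{s-\frac32}+|a_2|_{s-2}\le C .
\]
\end{lemma}

\begin{proof}
If $f\in H^{s-\frac12}$ then $f_\CH\in H^s$, so the argument of $\CB$ in \eqref{E:dtN} is in $H^{s-2}$. This gives the first claim. By (E), $\D_t\tr(Dv)^2=-2\tr(Dv)^3-2Dv\cdot D^2p$. Hence \eqref{E:dtD} yields the decomposition with
\[
\pi_1=\Delta^{-1}\big(2\tr(Dv)^3+4Dv\cdot D^2p_{v,v}+\Delta v\cdot\nabla p_{v,v}\big),\qquad
\pi_2=2\Delta^{-1}\big(Dv\cdot D^2(\ep\kappa_\CH)\big).
\]
The two arguments of $\Delta^{-1}$ are bounded in $H^{s-2}$ and $H^{s-\frac52}$ respectively. Finally, $\D_ta=-\nabla_N\D_tp_{v,v}-a\nabla_Nv\cdot N$.
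\end{proof}

\subsection{The equation for the mean curvature}
Since $\kappa=\nt\cdot N$ and $\Delta_\G N=\nt\kappa-|\Pi|^2N$, \eqref{E:dt} gives
\begin{equation}\label{E:dtk}
\D_t\kappa=\CK v,\qquad
\CK F:=-N\cdot\Delta_\G F-2\Pi\cdot\nt F=-\Delta_\G(F\cdot N)+F\cdot(\nt\kappa-|\Pi|^2N).
\end{equation}

\begin{lemma}\label{L:kappa}
For every weight $m$,
\begin{equation}\label{E:kappa}
\D_t^2\kappa+(a-\ep^2\Delta_\G)\CN\kappa=R,\qquad |R|_{s-\frac52,m}\le C(1+\|v\|_{s,m}).
\end{equation}
Moreover
\begin{equation}\label{E:N2}
|(\CN^2+\Delta_\G)f|_{s-\frac52+\gamma}\le C|f|_{s-1}.
\end{equation}
\end{lemma}

\begin{proof}
Call a term \emph{good} if it obeys the bound claimed for $R$. Terms bounded in $H^{s-\frac52+\gamma}$ are good.

\emph{Step 1. Reduction to $\Delta_\G a$.} Apply $\D_t$ to the first expression for $\CK v$ and use \eqref{E:dt}. We obtain $\D_t^2\kappa=\CK\D_tv+Q$. Here $Q$ is a sum of terms $\nt v\,\nt\nt v$ and $\Pi\,\nt v\,\nt v$, with coefficients that are polynomials in $N$. Terms of the second type are bounded in $H^{s-2}$. Terms of the first type are good because $H^{s-\frac32}$ multiplies $H^r$ for $|r|\le s-\frac32$, and $s-\frac52$ is interior to this range.

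On $\G$ we have $\D_tv=(a-\ep^2\CN\kappa)N-\ep^2\nt\kappa$. The second expression for $\CK$ therefore gives
\[
\D_t^2\kappa=-\Delta_\G a+\ep^2\Delta_\G\CN\kappa-|\Pi|^2(a-\ep^2\CN\kappa)-\ep^2|\nt\kappa|^2+Q .
\]
The functions $\Pi$, $\ep\CN\kappa$, $\ep\nt\kappa$ are bounded in $H^{s-2}$, and $a$, $\ep\Pi$ in $H^{s-1}$. So the third and fourth terms are good by \eqref{E:prods}. It remains to show that $\Delta_\G a-a\CN\kappa$ is good.

\emph{Step 2. Proof of \eqref{E:N2}.} For any function $u$ on $\Omega$ we have on $\G$
\[
\nabla_N(N_\CH\cdot\nabla u)=D^2u(N,N)+\CN N\cdot\nabla u,\qquad D^2u(N,N)=\Delta u-\Delta_\G u-\kappa\nabla_Nu .
\]
Computing the left side of the first identity by \eqref{E:normal}, we find
\begin{equation}\label{E:id}
\CN(\nabla_Nu)+\CB\big(2DN_\CH\cdot D^2u+N_\CH\cdot\nabla\Delta u\big)=\Delta u-\Delta_\G u-\kappa\nabla_Nu+\CN N\cdot\nabla u .
\end{equation}
With $u=f_\CH$ this is the following identity of \cite{SZ1}:
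\[
(\CN^2+\Delta_\G)f=-\kappa\CN f+\CN N\cdot\nabla f_\CH-2\CB(DN_\CH\cdot D^2f_\CH).
\]
The first and third rules in \eqref{E:prods}, with Lemma~\ref{L:ell}, give \eqref{E:N2}.

\emph{Step 3. The Rayleigh--Taylor coefficient.} Put $q=\tr(Dv)^2$. By \eqref{E:tame}, $\|q\|_{s-1,m}\le C\|v\|_{s,m}$. Applying \eqref{E:normal} to $|N_\CH|^2$ gives $N\cdot\CN N=\CB|DN_\CH|^2$. Hence \eqref{E:id} with $u=p_{v,v}$ becomes
\[
\CN a=-a\kappa+r,\qquad r=q+a\,\CB|DN_\CH|^2+\CB\big(2DN_\CH\cdot D^2p_{v,v}-N_\CH\cdot\nabla q\big).
\]
By the second rule in \eqref{E:prods}, $|r|_{s-\frac32,m}\le C(1+\|v\|_{s,m})$. Thus $\CN r$ is good, and by \eqref{E:N2} so is $\Delta_\G a-\CN(a\kappa)$. Finally, \eqref{E:normal} applied to $a_\CH\kappa_\CH$ gives
\[
\CN(a\kappa)-a\CN\kappa=\kappa\CN a-2\CB(\nabla a_\CH\cdot\nabla\kappa_\CH).
\]
This is good by the first and third rules in \eqref{E:prods}.
\end{proof}

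\subsection{The operator $L$}
Assume $\ep>0$. Let either $b=1$, or $b=a$ with $a\ge1/M$. Define
\[
\CN_1f=\CN f+\int_\G f\,dS,\qquad\CA=b-\ep^2\Delta_\G,\qquad L=\CA\CN_1,\qquad\la f,g\ra=\int_\G f\,\CN_1g\,dS .
\]
The norm $[f]=\la f,f\ra^{1/2}$ is equivalent to $|f|_{\frac12}$, and
\[
\la Lf,g\ra=\alpha(\CN_1f,\CN_1g),\qquad\alpha(F,G)=\int_\G\big(bFG+\ep^2\nt F\cdot\nt G\big)\,dS .
\]
So $L$ is self-adjoint for $\la\cdot,\cdot\ra$, with domain $H^{\frac72}$ and compact resolvent. Its spectrum lies in $[c_0,\infty)$, where $c_0\in(0,1]$ is independent of $\ep$. By elliptic regularity its eigenfunctions belong to $H^s$. Put
\[
\lambda_j=2^j(1+\ep^24^j),\qquad I_0=[c_0,\lambda_1),\qquad I_j=[\lambda_j,\lambda_{j+1})\quad(j\ge1),
\]
so that $2\le\lambda_{j+1}/\lambda_j\le8$. Let $\CV_j$ be the finite dimensional spectral subspace of $L$ for $I_j$, and let $f_j$ be the orthogonal projection of $f$ to $\CV_j$.

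\begin{lemma}\label{L:bern}
For $f\in\CV_j$ and $1-s\le r\le s$,
\begin{equation}\label{E:bern}
|f|_r\le C2^{j(r-\frac12)}[f].
\end{equation}
For $s-\frac52\le r\le s-1$ and every weight $m$,
\begin{equation}\label{E:equiv}
|f|_{r,m}^2\approx\sum_jm_j^24^{j(r-\frac12)}[f_j]^2 .
\end{equation}
\end{lemma}

\begin{proof}
Let $A(r)$ be the best constant in \eqref{E:bern} for a fixed $j$, and let $A_*=1+A(s)+A(1-s)<\infty$. Since $A(\frac12)\le C$, interpolation gives $A(r)\le CA_*^{\vartheta}$ with $\vartheta=\vartheta(r)<1$ whenever $1-s<r<s$.

Let $f\in\CV_j$ and $[f]=1$. Then $L^{\pm1}f\in\CV_j$ and $[L^{\pm1}f]\le C\lambda_j^{\pm1}$. Apply \eqref{E:semi} to the equation $\CA(\CN_1f)=Lf$, putting the right side into either of the two terms allowed there. This gives
\[
|f|_s\le C\min\big\{|Lf|_{s-1},\ \ep^{-2}|Lf|_{s-3}\big\}+C|f|_{s-\delta}.
\]
Using the first entry if $\ep2^j\le1$ and the second otherwise, we obtain
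\[
A(s)\le C\big(A(s-1)+A(s-3)+A(s-\delta)\big).
\]
Next, with $g=L^{-1}f$, we have $|f|_{1-s}\le C(|g|_{2-s}+\ep^2|g|_{4-s})$. Since $\lambda_j=2^j+\ep^28^j$, it follows that
\[
A(1-s)\le C\big(A(2-s)+A(4-s)\big).
\]
Because $s>2$, all five exponents on the right sides lie strictly between $1-s$ and $s$. Thus $A_*\le CA_*^\vartheta$ for some $\vartheta<1$, which proves \eqref{E:bern}.

By \eqref{E:bern} with $r=s$ and $r=1-s$, and the inequality $|\la f,g\ra|\le C|f|_s|g|_{1-s}$, the maps $f\mapsto P_kf_j$ and $f\mapsto(P_kf)_j$ have norm at most $C2^{-(s-\frac12)|j-k|}$ on $H^{\frac12}$. Since $|r-\frac12|+\delta<s-\frac12$, Schur's test gives \eqref{E:equiv}.
\end{proof}

Identify $\G_t$ with $\G_0$ by the flow of $v$, so that $\D_t$ becomes $\p_t$. A dot denotes the time derivative of an operator or a bilinear form in these coordinates. We write $\beta$ for the time derivative of the form $\la\cdot,\cdot\ra$.

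\begin{lemma}\label{L:dotL}
If $f\in\CV_i$, $g\in\CV_j$ and $[f]=[g]=1$, then
\[
|\beta(f,g)|\le C2^{-(s-1)|i-j|},\qquad|\la\dot Lf,g\ra|\le C\lambda_{\max\{i,j\}}2^{-(s-1)|i-j|}.
\]
\end{lemma}

\begin{proof}
Suppose $i\ge j$ and put $\varrho=2^{-(s-1)(i-j)}$. We estimate $\beta(f,g)$, which is symmetric, and both $\la f,\dot Lg\ra$ and $\la\dot Lf,g\ra$. By Lemma~\ref{L:dt} and \eqref{E:bern},
\[
|\beta(f,g)|=\Big|\int_\G f(\dot\CN_1g+\theta\CN_1g)\,dS\Big|\le C|f|_{\frac32-s}|g|_{s-\frac12}\le C\varrho .
\]
Put $F=\CN_1f$ and $G=\CN_1g$. Differentiating $\alpha(F,G)=\int F\CA G\,dS$ with $F$ and $G$ held fixed, and using $\CA F=Lf$, $\CA G=Lg$, we get
\[
\la f,\dot Lg\ra=\dot\alpha(F,G)-\int_\G\theta F\,Lg\,dS+\int_\G Lf\,\dot\CN_1g\,dS .
\]
The last term is at most $C|Lf|_{\frac32-s}|g|_{s-\frac12}\le C\lambda_i\varrho$. The middle term is at most
\[
C|F|_{\frac32-s}|Lg|_{s-\frac32}\le C\lambda_j2^{i-j}\varrho\le C\lambda_i\varrho .
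\]
By \eqref{E:dt},
\[
\dot\alpha(F,G)=\int_\G\big((\D_tb+\theta b)FG+\ep^2(\theta I+B+B^*)\nt F\cdot\nt G\big)\,dS .
\]
Lemma~\ref{L:dt} and \eqref{E:bern} bound this by
\[
C\big(|F|_{\frac32-s}+\ep|F|_{2-s}\big)|G|_{s-\frac32}+C\ep^2|F|_{3-s}|G|_{s-1}\le C\big(2^i+\ep2^{\frac32i}+\ep^28^i\big)\varrho\le C\lambda_i\varrho .
\]
Hence $|\la f,\dot Lg\ra|\le C\lambda_i\varrho$. Finally, differentiating the symmetry relation $\la Lf,g\ra=\la f,Lg\ra$ gives
\[
\la\dot Lf,g\ra=\la f,\dot Lg\ra+\beta(f,Lg)-\beta(Lf,g),
\]
which has the same bound.
\end{proof}

\begin{lemma}\label{L:fc}
Let $\psi_j>0$ satisfy $\psi_i/\psi_j\le C4^{(s-1-\delta)|i-j|}$. Let $\psi\in C_0^\infty(0,\infty)$ be real, with $|\lambda^k\psi^{(k)}(\lambda)|\le C\psi_j$ on $I_j$ for $k\le3$. If $f$ is $C^1$ in time with values in $H^{\frac12}$, then
\[
\Big|\frac d{dt}\la\psi(L)f,f\ra-2\la\psi(L)f,\D_tf\ra\Big|\le C\sum_j\psi_j[f_j]^2 .
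\]
\end{lemma}

\begin{proof}
For a regular solution $L$ is a $C^1$ family of operators from $H^{\frac72}$ to $H^{\frac12}$, and $\p_t(z-L)^{-1}=(z-L)^{-1}\dot L(z-L)^{-1}$. By the Helffer--Sj\"ostrand formula, $\psi(L)$ is a $C^1$ family of bounded operators on $H^{\frac12}$. Its derivative $T$ satisfies the Daleckii--Krein formula (see \cite{BS}): for eigenfunctions $e,e'$ with eigenvalues $\lambda,\lambda'$,
\[
\la Te,e'\ra=\Psi(\lambda,\lambda')\la\dot Le,e'\ra,\qquad\Psi(\lambda,\lambda')=\frac{\psi(\lambda)-\psi(\lambda')}{\lambda-\lambda'},\qquad\Psi(\lambda,\lambda)=\psi'(\lambda).
\]
The quantity to be estimated is $\beta(\psi(L)f,f)+\la Tf,f\ra$.

Rescale $I_i\times I_j$ to the unit square. There $\Psi$ has $C^2$ norm at most $C\max\{\psi_i,\psi_j\}/\lambda_{\max\{i,j\}}$. For $|i-j|\le1$ this follows by writing $\Psi$ as an average of $\psi'$, and otherwise from $|\lambda-\lambda'|\ge\frac12\lambda_{\max\{i,j\}}$. Extend $\Psi$ periodically from a larger square and expand it in a Fourier series. The series converges absolutely, with the same bound for the sum of the coefficients. Each of its terms is a product of unimodular functions of $\lambda$ and of $\lambda'$, which act unitarily on the complexifications of $\CV_i$ and $\CV_j$. Lemma~\ref{L:dotL} therefore gives
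\[
|\beta(\psi(L)f_i,f_j)|+|\la Tf_i,f_j\ra|\le C\max\{\psi_i,\psi_j\}2^{-(s-1)|i-j|}[f_i][f_j]\le C2^{-\delta|i-j|}\sqrt{\psi_i\psi_j}\,[f_i][f_j].
\]
Now sum over $i$ and $j$.
\end{proof}

\section{Main results}\label{S:4}

\noindent{\bf Definition of the energy and statements of the theorems.}
Fix a nonnegative $\chi_0\in C_0^\infty(0,\infty)$ equal to $1$ on $[c_0,10]$. Given a weight $m$, put
\[
w_j=m_j^24^{j(s-3)},\qquad\phi(\lambda)=\sum_{j\ge0}w_j\chi_0(\lambda/\lambda_j),
\]
and define
\[
E=\tfrac12\la\phi(L)\D_t\kappa,\D_t\kappa\ra+\tfrac12\la L\phi(L)\kappa,\kappa\ra .
\]
Let $\omega=Dv-(Dv)^*$ be the vorticity.

\begin{proposition}\label{P:energy}
In the setting of Section~3.3, suppose that $U\in X^{s+\delta}$. Then
\[
1+E^{\frac12}+\|\omega\|_{s-1,m}\approx1+\|U\|_{s,m}.
\]
\end{proposition}

\begin{theorem}\label{T:main}
Let $n\ge2$, $s>\frac n2+1$ and $M>0$. There are $c,C>0$ with the following property. Let $U_0\in\Lambda^s(M)$, and suppose that either
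\begin{enumerate}
\item[(a)] $\ep\in[0,1]$, $a\ge1/M$ initially, and $T=c$; or
\item[(b)] $\ep\in(0,1]$ and $T=c\sqrt\ep$.
\end{enumerate}
Then \textup{(E)}, \textup{(BC)} has a unique solution $U\in C([0,T];X^s)$ with $U(0)=U_0$. It stays in $\Lambda^s(C)$, and in case \textup{(a)} it satisfies $a\ge1/C$. If $U_0\in X^\sigma$ for some $\sigma>s$, then $U\in C([0,T];X^\sigma)$.
\end{theorem}

\begin{theorem}\label{T:limit}
Let $U$ be a solution in $X^s$ on any interval $[0,T]$. If $\ep=0$, assume that \textup{(RT)} holds on $[0,T]$. Suppose $\ep_k\to\ep$ and $U_k(0)\to U(0)$ in $X^s$. Then for large $k$ the corresponding solutions $U_k$ exist on $[0,T]$, and $U_k\to U$ in $X^s$ uniformly on $[0,T]$.
\end{theorem}

For $\ep=0$ the convergence means that $h_k\to h$ and $v_k\circ\Phi_{h_k}\to v\circ\Phi_h$ in $H^s$, and that $\ep_k|h_k|_{s+1}\to0$. In particular the theorem applies to fixed data with $\G_0\in H^{s+1}$ and $v_0\in H^s$. To state the rate, set
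\[
\mathbf d(U_1,U_2)^2=\int_{\Omega_1\cap\Omega_2}|v_1-v_2|^2\,dx+\int_{\Omega_1\triangle\Omega_2}\dist(x,\G_2)\,dx .
\]
For nearby domains the last integral is comparable to $|h_1-h_2|_0^2$.

\begin{theorem}\label{T:rate}
In Theorem~\ref{T:limit} let $\ep=0$. There is $C$, depending on $U$, such that for large $k$
\[
\sup_{[0,T]}\mathbf d(U_k,U)\le C\Big(\mathbf d\big(U_k(0),U(0)\big)+\ep_k^{\min\{2,\,4s/5\}}\Big).
\]
\end{theorem}

We will use two known results.
\begin{enumerate}
\item[(K1)] \cite[Theorem B]{SZ2} Let $\ep>0$ be fixed and let $\sigma=3k>\frac n2+1$ with $k$ an integer. Data in $\Lambda^\sigma(M)$ give a solution in $C([0,T];X^\sigma)$, where $T>0$ depends on $\ep$, $\sigma$, $M$ and the chart.
\item[(K2)] \cite[Theorems 1.3 and 1.4]{IPTT} For $\ep=0$ and $s>\frac n2+1$, solutions in $C([0,T];X^s)$ that satisfy (RT) are determined by their initial data.
\end{enumerate}

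\begin{proof}[Proof of Proposition~\ref{P:energy}]
Since $\phi\approx w_j$ on $I_j$, \eqref{E:equiv} gives
\begin{equation}\label{E:E}
E\approx|\D_t\kappa|_{s-\frac52,m}^2+|\kappa|_{s-2,m}^2+\ep^2|\kappa|_{s-1,m}^2 .
\end{equation}
In local coordinates on $\G_*$ we have $\kappa=-k^{ij}\p_i\p_jh+k_0$. Here $k^{ij}$ and $k_0$ are smooth functions of $(y,h,\nabla h)$, and $(k^{ij})$ is uniformly positive. The functions $k^{ij}$, $k_0$, $\ep\p k^{ij}$, $\ep\p k_0$ are bounded in $H^{s-1}$. Therefore
\[
|\kappa+k^{ij}\p_i\p_jh|_{s-2,m}\le C,\qquad|\ep\p\kappa+k^{ij}\p_i\p_j(\ep\p h)|_{s-2,m}\le C(1+|h|_{s,m}).
\]
By \eqref{E:dtk} we also have $|\D_t\kappa+N\cdot\Delta_\G v|_{s-2}\le C$. These three bounds give the upper estimate directly. The lower estimate follows from them and from \eqref{E:hell} and \eqref{E:vell}.
\end{proof}

The next estimate is linear in the weighted norm, and its constant involves only the unweighted one.

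\begin{lemma}\label{L:apriori}
Let $\ep>0$, and let $U\in C([0,T];X^{s+\delta})$ be a regular solution with values in $\Lambda^s(M)$. Suppose either that $a\ge1/M$ on $[0,T]$ and $T\le1$, or that $T\le\sqrt\ep$. Then for every weight $m$,
\[
1+\|U(t)\|_{s,m}\le C\big(1+\|U(0)\|_{s,m}\big),\qquad0\le t\le T .
\]
\end{lemma}

\begin{proof}
Put $\CM=1+\|U\|_{s,m}$. In the first case take $b=a$ and $\Theta=1$. In the second take $b=1$ and $\Theta=\ep^{-1/2}$. By \eqref{E:kappa},
\[
\D_t^2\kappa+L\kappa=R_1:=R+b\int_\G\kappa\,dS+(b-a)\CN\kappa .
\]
By \eqref{E:E}, $|\kappa|_{s-\frac32,m}^2\le|\kappa|_{s-2,m}|\kappa|_{s-1,m}\le C\ep^{-1}E$. Hence in both cases $|R_1|_{s-\frac52,m}\le C\Theta\CM$.

Let $\phi_J$ be the sum of the first $J$ terms of $\phi$, and define $E_J$ with $\phi_J$ in place of $\phi$. Apply Lemma~\ref{L:fc} to $\psi=\phi_J$, $\psi_j=w_j$, $f=\D_t\kappa$, and then to $\psi=\lambda\phi_J$, $\psi_j=\lambda_jw_j$, $f=\kappa$. Its hypotheses hold uniformly in $J$, because
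\[
\max\{|s-3|,\ |s-\tfrac52|,\ |s-\tfrac32|\}+\delta\le s-1-\delta .
\]
The terms containing $L\kappa$ cancel, and \eqref{E:equiv} yields
\[
\frac d{dt}E_J\le CE+\la\phi_J(L)\D_t\kappa,R_1\ra\le C\Theta\CM^2 .
\]
Integrating and letting $J\to\infty$, we obtain $E(t)\le E(0)+C\Theta\int_0^t\CM^2$.

The vorticity solves $\D_t\omega=-(Dv)^*\omega-\omega Dv$. By \eqref{E:tame} the right side is at most $C\CM$ in $H^{s-1}_m$. Extend $v$, $\omega(0)$ and this right side to $\RR^n$. Transport by a field bounded in $H^s(\RR^n)$ is bounded on $H^r$, $0\le r\le s$, over times at most $1$ \cite[Chapter 3]{BCD}. It is therefore bounded on $H^{s-1}_m$. Restricting to $\Omega_t$ gives
\[
\|\omega(t)\|_{s-1,m}\le C\|\omega(0)\|_{s-1,m}+C\int_0^t\CM .
\]
By Proposition~\ref{P:energy}, $\CM(t)^2\le C\CM(0)^2+C\Theta\int_0^t\CM^2$. Since $\Theta T\le1$, Gronwall's inequality finishes the proof.
\end{proof}

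\begin{lemma}\label{L:unique}
For $\ep>0$, two solutions in $C([0,T];X^s)$ with the same initial data coincide.
\end{lemma}

\begin{proof}
We may work on a short interval, in one chart, with constants depending on $\ep$ and on the two solutions. We have $h_i\in H^{s+1}$, $\p_th_i\in H^{s-\frac12}$ and $\nabla p_i\in H^{s-\frac32}$. On $\Omega_1$, with $\D_t=\p_t+\nabla_{v_1}$, define
\[
\zeta=h_2-h_1,\qquad\Psi=\Phi_{h_2}\circ\Phi_{h_1}^{-1}=\mathrm{id}+Y,\qquad w=v_2\circ\Psi-v_1 .
\]
Then $Y=\CP\zeta\circ\Phi_{h_1}^{-1}$ and $\nabla\cdot w=\tr((Dv_2\circ\Psi)DY)$. Put $\psi=\Delta^{-1}\nabla\cdot w$ and $w_0=w-\nabla\psi$, so that $w_0$ is divergence free. With $Z=\|w_0\|_0+|\zeta|_1$ we have
\[
\|Y\|_{\frac32}+\|\psi\|_{\frac52}+\|w\|_0+|w_0\cdot N_1|_{-\frac12}\le CZ .
\]

\emph{The boundary.} Let $(V_i,W_i)$ be the components of $v_i|_{\G_i}$ in the coordinates $(y,z)$. Then $V_i\in H^{s-\frac12}(\G_*)$ is Lipschitz and $\p_th_i+V_i\cdot\nabla h_i=W_i$. Subtracting, we obtain
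\begin{equation}\label{E:zeta}
\p_t\zeta+V_2\cdot\nabla\zeta=\frac{w\cdot N_1}{\nu\cdot N_1}+c_1\zeta=\frac{w_0\cdot N_1}{\nu\cdot N_1}+r,\qquad|r|_1\le CZ,
\end{equation}
where $c_1$ is bounded in $H^{s-1}$. Hence $|\p_t\zeta|_{-\frac12}\le CZ$ and $\|\D_tY\|_0\le CZ$.

\emph{The interior.} By (E),
\[
\D_tw+\nabla(p_2\circ\Psi-p_1)=(Dv_2\circ\Psi)(\D_tY-w)+(DY)^*(\nabla p_2\circ\Psi).
\]
The right side is $O(Z)$ in $L^2$, because $H^{\frac12}\cdot H^{s-\frac32}\subset L^2$. We multiply by $w_0$ and integrate. Note that $\D_t\nabla\psi=\nabla\D_t\psi-(Dv_1)^*\nabla\psi$, and that $\D_t\psi\in H^1_0$, so its gradient is orthogonal to $w_0$. It follows that
\begin{equation}\label{E:w0}
\frac12\frac d{dt}\|w_0\|_{L^2(\Omega_1)}^2+\ep^2\int_{\G_1}(\kappa_2-\kappa_1)\,w_0\cdot N_1\,dS=O(Z^2).
\end{equation}

\emph{The curvature.} The area of the graph of $h$ is $\int_{\G_*}F(y,h,\nabla h)\,dy$, where $F(y,z,\xi)$ is smooth and $F_{\xi\xi}>0$. If $J(y,z)$ is the Jacobian of $y+z\nu(y)$, then $\nu\cdot N\,dS=J\,dy$ and $J\kappa=-\operatorname{div}F_\xi+F_z$. Subtract these formulas for $h_2$ and $h_1$. The two first order terms containing $F_{\xi z}$ combine into a term of order zero, and we get
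\[
J(y,h_1)(\kappa_2-\kappa_1)=-\operatorname{div}(G\nabla\zeta)+c_2\zeta .
\]
Here $G$ is the average of $F_{\xi\xi}$ along the segment from $h_1$ to $h_2$. It is positive and Lipschitz in $(t,y)$, and $c_2$ is bounded in $H^{s-1}$. By \eqref{E:zeta} and integration by parts, the integral in \eqref{E:w0} equals
\[
\int_{\G_*}\big(-\operatorname{div}(G\nabla\zeta)+c_2\zeta\big)(\p_t\zeta+V_2\cdot\nabla\zeta-r)\,dy=\frac12\frac d{dt}\int_{\G_*}G\nabla\zeta\cdot\nabla\zeta\,dy+O(Z^2).
\]
Also $\frac d{dt}|\zeta|_0^2\le C|\zeta|_{\frac12}|\p_t\zeta|_{-\frac12}\le CZ^2$. Thus $\|w_0\|_{L^2}^2+\ep^2\int G\nabla\zeta\cdot\nabla\zeta+|\zeta|_0^2$ is comparable to $Z^2$ and has derivative $O(Z^2)$. It vanishes initially, so it vanishes identically.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{T:main} and~\ref{T:limit}]
Uniqueness is Lemma~\ref{L:unique} for $\ep>0$. For $\ep=0$ it follows from (K2), since $a$ is continuous along any solution. For a solution in $\Lambda^s(M)$, the kinematic condition bounds $\p_th$ in $H^{s-1}$, and (E) bounds $\p_t(v\circ\Phi_h)$ in $H^{s-\frac32}$. Hence
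\begin{equation}\label{E:lip}
\|\p_tU\|_{s-2}\le C .
\end{equation}

\emph{Step 1. Smooth data with $\ep>0$.} Fix $\sigma=3k\ge\max\{n+10,s+1\}$ and take the solution given by (K1). Let $s'=s-\delta/2$. The sequence $m_j=2^{j\delta/2}$ is a weight for the exponent $s'$, and $X^{s'}_m=X^s$.

Consider an interval $[0,T']\subset[0,T]$ on which $U\in\Lambda^{s'}(2M)$ and, in case (a), $a\ge1/(2M)$. Lemma~\ref{L:apriori} at the exponent $s'$ gives $\|U\|_s\le C$ there. By \eqref{E:lip} and interpolation, $\|U(t)-U(0)\|_{s'}\le Ct^{\vartheta}$ for some $\vartheta>0$. The map $U\mapsto a\in C^0$ is continuous on $X^{s'}$ by Lemma~\ref{L:ell}, hence uniformly continuous on the compact subset $\Lambda^s(C)$. So for small $c$ the conditions defining $T'$ hold with room to spare, and they persist as long as the solution exists in $[0,T]$.

Now apply Lemma~\ref{L:apriori} finitely many times, each time with a power weight that raises the exponent by at most $\delta$. This bounds $\|U\|_\sigma$. By (K1) the solution extends to $[0,T]$.

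\emph{Step 2. General data.} Every state is a limit of smooth states with $\ep_k>0$. Indeed, smooth $h$ and $v\circ\Phi_h$. Take $\ep_k=\ep$ if $\ep>0$, and otherwise let $\ep_k\to0$ so fast that $\ep_k|h_k|_{s+1}\to0$. The divergence created in this way tends to $0$ in $H^{s-1}$. Remove it by subtracting the gradient of the Newtonian potential of a compactly supported extension.

Let $U_k(0)\to U_0$ be any such sequence. By Step 1, with $2M$ in place of $M$, the solutions $U_k$ exist on a common interval $[0,T]$ and stay in $\Lambda^s(C)$. A convergent sequence in $X^s$ has uniformly small high frequency tails. So there is a weight with $m_j\to\infty$ such that $U_k(0)$ is bounded in $X^s_m$. By Lemma~\ref{L:apriori}, $U_k(t)$ is bounded in $X^s_m$, which embeds compactly in $X^s$.

By \eqref{E:lip} and the Arzel\`a--Ascoli theorem, $(U_k)$ is precompact in $C([0,T];X^s)$. Every limit point solves (E), (BC) with data $U_0$. By uniqueness the whole sequence converges.

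If $U_0\in X^\sigma$ with $\sigma>s$, choose the approximations to converge in $X^\sigma$, and use an exponent larger than $\sigma+1$ in Step 1. The iteration in that step bounds $U_k$ in $X^\sigma$ on $[0,T]$, and the compactness argument applies at the exponent $\sigma$. This proves Theorem~\ref{T:main}.

\emph{Step 3. Continuity.} Let $\ep_k\to\ep$ and $U_k(0)\to U(0)$, with data that need not be smooth. On the common interval given by Theorem~\ref{T:main}, Step 2 provides regular solutions $U_k'$ with smooth data and $\ep_k'>0$ such that
\[
|\ep_k'-\ep_k|+\sup_t\|U_k'-U_k\|_s\le1/k .
\]
By Step 2 again $U_k'\to U$, and so $U_k\to U$ on this interval. The curve $U([0,T])$ is compact. It is covered by finitely many charts with a single value of $M$, and $a$ has a positive lower bound on it if $\ep=0$. The length of the local interval is therefore bounded below, and finitely many steps give Theorem~\ref{T:limit}.
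\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:rate}]
By Theorem~\ref{T:limit}, both $U_k$ and $U$ are uniform limits of regular solutions. So it suffices to compare two regular solutions $U_1,U_2$ close to $U$, with parameters at most $\bar\ep$. Write $p_i$ for $p_{v_i,v_i}$, and set $w=v_1-v_2$, $\widetilde\Omega=\Omega_1\cap\Omega_2$ and
\[
D=\frac12\int_{\widetilde\Omega}|w|^2\,dx+\int_{\Omega_1\setminus\Omega_2}p_1\,dx+\int_{\Omega_2\setminus\Omega_1}p_2\,dx .
\]
By (RT) and \eqref{E:basic}, $p_i\approx\dist(\cdot,\G_i)$ near $\G_i$. Hence $D\approx\mathbf d^2$. The domain $\widetilde\Omega$ is bounded by the graph of $\min\{h_1,h_2\}$, so it is uniformly Lipschitz. Almost everywhere on $\G_1\cap\G_2$ the derivatives of $h_1$ and $h_2$ agree, and that set contributes no flux.

Let $f=\ep_2^2\nabla\kappa_{2,\CH}-\ep_1^2\nabla\kappa_{1,\CH}$. Then $(\p_t+\nabla_{v_1})w=-\nabla(p_1-p_2)-\nabla_wv_2+f$, and therefore
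\[
\frac12\frac d{dt}\int_{\widetilde\Omega}|w|^2\le CD+\int_{\p\widetilde\Omega}|w|^3+\int_{\widetilde\Omega}w\cdot f-\int_{\G_2\cap\Omega_1}p_1\,w\cdot N_2+\int_{\G_1\cap\Omega_2}p_2\,w\cdot N_1 .
\]
The cubic term is at most $C\int_{\widetilde\Omega}|w|^2(|w|+|Dw|)\le CD$, by the $W^{1,1}$ trace inequality. On the other hand,
\[
\frac d{dt}\int_{\Omega_1\setminus\Omega_2}p_1=\int_{\Omega_1\setminus\Omega_2}(\p_t+\nabla_{v_1})p_1+\int_{\G_2\cap\Omega_1}p_1\,w\cdot N_2 ,
\]
and similarly with the indices exchanged. The boundary terms containing the pressures cancel in $dD/dt$.

In Lemma~\ref{L:dt}, $\pi_1$ is Lipschitz and $\pi_2\in C^{1/2}$, and both vanish on the boundary. So the last volume integral is at most
\[
C|h_1-h_2|_0^2+C\bar\ep\,|h_1-h_2|_0^{3/2}\le C(D+\bar\ep^{\,4}).
\]
Finally $\|\nabla\kappa_{i,\CH}\|_{s-\frac52}\le C$. If $s\ge\frac52$, this gives $\int w\cdot f\le C(D+\bar\ep^{\,4})$. If $s<\frac52$, put $r=\frac52-s\in(0,\frac12)$. Extension by zero is bounded on $H^r(\widetilde\Omega)$, and $w$ is bounded in $H^s(\widetilde\Omega)$. Thus
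\[
\int_{\widetilde\Omega}w\cdot f\le C\bar\ep^{\,2}\|w\|_{H^r(\widetilde\Omega)}\le C\bar\ep^{\,2}\|w\|_{L^2(\widetilde\Omega)}^{1-r/s}\le C\big(D+\bar\ep^{\,8s/5}\big).
\]
Gronwall's inequality completes the proof.
\end{proof}

\section{Examples: sharpness of the rate and of the sign condition}\label{S:5}

\subsection{The rate $\ep^2$}
Let $\Omega_t=\{r_1<|x|<r_2\}$ and $v=\alpha(t)x/|x|^n$, with $\alpha(0)\ne0$. Hopf's lemma gives (RT). The problem reduces to $r_i'=\alpha r_i^{1-n}$ and
\[
\alpha'\int_{r_1}^{r_2}r^{1-n}\,dr+\frac{\alpha^2}2\big(r_2^{2-2n}-r_1^{2-2n}\big)=-(n-1)\ep^2\Big(\frac1{r_1}+\frac1{r_2}\Big).
\]
The solution is smooth in $\ep^2$, and $\p\alpha/\p(\ep^2)\neq0$ for small $t>0$. So the exponent $2$ in Theorem~\ref{T:rate} cannot be increased, even for smooth data.

\subsection{Failure of the sign condition}

\begin{theorem}\label{T:nec}
Let $U_*\in X^s$ be a state with $\ep=0$ and $\min a\le0$, and let $\eta,M>0$. There are $c,K>0$ and, for all large $\lambda$, smooth data $(\Omega_0,v^\lambda)$ with the following property. For every $\ep\in[0,c/\lambda]$ the initial state is within $\eta$ of $U_*$ in $X^s$, and no regular solution with these data stays in $\Lambda^s(M)$ on $[0,K\lambda^{-1/2}]$.
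\end{theorem}

For $\ep>0$, solutions with smooth data are regular by Theorem~\ref{T:main}. The choice $\ep=c/\lambda$ therefore shows that the time $\sqrt\ep$ for the bound in Theorem~\ref{T:main}(b) is of the right order. For $s\ge n+10$ every solution in $C([0,T];X^s)$ is regular. At these exponents the choice $\ep=0$ shows that the problem without surface tension is ill posed in the sense of Hadamard at \emph{every} state that violates (RT).

\begin{proof}
\emph{Step 1. The data.} For a fixed domain, $a=a[v]$ is quadratic in $v$. If $w$ is a rigid rotation, then $\tr(Dw)^2<0$, so $a[w]<0$ by Hopf's lemma. Since $a[v+\tau w]+a[v-\tau w]=2a[v]+2\tau^2a[w]$, an arbitrarily small perturbation makes $a$ negative somewhere. We may thus choose a smooth state $(\Omega_0,v_0)$ within $\eta/3$ of $U_*$, and a boundary point at which $a=a_0<0$.

Take local coordinates $y$ on $\G_*$ centered at this point, such that the metric $g$ of $\G_0$ is Euclidean at $y=0$. Let $\rho=\lambda^{-3/4}$, and let $\chi_1\in C_0^\infty(\RR^{n-1})$ be real with $\int\chi_1^2=2$. Define
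\[
\varphi_0(y)=\rho^{-\frac{n-1}2}\chi_1(y/\rho)\cos\lambda y_1,\qquad v^\lambda=v_0+\eta_1\lambda^{-s-\frac12}\nabla\CH\varphi_0,\qquad c=(|a_0|/2)^{\frac12}.
\]
For every real $r$ we have $|\varphi_0|_r\le C_r\lambda^r$. So the data are within $\eta$ of $U_*$ if $\eta_1>0$ is fixed and small and $\lambda$ is large.

\emph{Step 2. A moving test function.} Suppose that along a sequence $\lambda\to\infty$ there are $\ep\le c/\lambda$ and regular solutions in $\Lambda^s(M)$ on $[0,K\lambda^{-1/2}]$. In the chart, $\D_t=\p_t+V\cdot\nabla_y$ on the boundary, with $|V|_{s-\frac12}\le C$. Let $y(t)$ be the trajectory of $V$ starting at $0$, and set $\varphi(t,y)=\varphi_0(y-y(t))$.

By \eqref{E:lip}, the solutions converge to $(\Omega_0,v_0)$ in $X^{s'}$ for $s'<s$, uniformly on these intervals. Hence $a\to a_0$ and $g\to I$ uniformly on the support of $\varphi$. We claim that, uniformly in time,
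\begin{align}
|(a-a_0)\varphi|_r&=o(\lambda^r),&&|r|<s-1,\label{E:q1}\\
|(\Delta_\G+\lambda^2)\varphi|_r&=o(\lambda^{r+2}),&&1-s<r<s-2,\label{E:q2}\\
|(\CN-\lambda)\varphi|_r&=o(\lambda^{r+1}),&&|r|<s-1,\label{E:q3}\\
|\D_t\varphi+\theta\varphi|_r&=O(\lambda^{r+\frac14}),&&|r|\le s-\tfrac32.\label{E:q4}
\end{align}
The first three hold with $O$ in place of $o$ on the closed ranges, by Lemmas~\ref{L:prod} and~\ref{L:ell}. By interpolation it is enough to prove each of them for one value of $r$.

For \eqref{E:q1} take $r=0$; the same argument applies to $(\sqrt{\det g}-1)\varphi$. For \eqref{E:q2} take $r=-1$ and write
\[
\sqrt{\det g}\,(\Delta_\G+\lambda^2)\varphi=\p_i\big((\sqrt{\det g}\,g^{ij}-\delta^{ij})\p_j\varphi\big)+(\Delta_y+\lambda^2)\varphi+\lambda^2(\sqrt{\det g}-1)\varphi .
\]
Each term is $o(\lambda)$ in $H^{-1}$. For \eqref{E:q3} take $r=s-\frac52$. By \eqref{E:N2} and \eqref{E:q2}, $|(\CN^2-\lambda^2)\varphi|_r=o(\lambda^{r+2})$. By \eqref{E:Nnorm}, $(\CN+\lambda)^{-1}$ has norm at most $C/\lambda$ on $H^r$, and \eqref{E:q3} follows.

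For \eqref{E:q4} write $V(y)-V(y(t))=W(y)(y-y(t))$, where $W$ is the average of $DV$ along the segment. Since $s-\frac32>\frac{n-1}2$, scaling shows that $W$ is locally bounded in $H^{s-\frac32}$. The function $(y-y(t))\otimes\nabla\varphi$ has $H^r$ norm $O(\rho\lambda^{r+1})$. This gives \eqref{E:q4}.

\emph{Step 3. Growth.} Define
\[
z_0=\lambda^{s-2}\int_\G\kappa\varphi\,dS,\qquad z_1=\lambda^{s-\frac52}\int_\G\D_t\kappa\,\varphi\,dS .
\]
By \eqref{E:dtk}, $|z_1|\le C$ with $C$ independent of $K$. The functions $\CN\kappa$, $\ep\CN\kappa$ and $\kappa$ are bounded in $H^{s-3}$, $H^{s-2}$ and $H^{s-2}$ respectively, and $\ep\lambda\le c$. Hence \eqref{E:q1}--\eqref{E:q3} give
\[
\int_\G\CN\kappa\,(a-\ep^2\Delta_\G)\varphi\,dS=-\mu^2\lambda\int_\G\kappa\varphi\,dS+o(\lambda^{3-s}),\qquad\mu^2=|a_0|-\ep^2\lambda^2\in[\tfrac12|a_0|,|a_0|].
\]
In the time $\tau=\lambda^{1/2}t$, equation \eqref{E:kappa} with $m\equiv1$ and \eqref{E:q4} now yield
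\[
\frac{dz_0}{d\tau}=z_1+o(1),\qquad\frac{dz_1}{d\tau}=\mu^2z_0+o(1),\qquad0\le\tau\le K .
\]
Since $\G_0$ and $v_0$ are smooth, $z_0(0)=o(1)$. By \eqref{E:dtk}, \eqref{E:q2} and \eqref{E:q3},
\[
z_1(0)=-\eta_1\lambda^{-3}\int_{\G_0}\CN\varphi_0\,\Delta_\G\varphi_0\,dS+o(1)=\eta_1+o(1).
\]
Thus $z_1=\eta_1\cosh(\mu K)+o(1)$ at $\tau=K$. For large $K$ this contradicts $|z_1|\le C$.
\end{proof}

\section{Appendix: Basic estimates}\label{S:6}

\subsection{Sobolev norms}
Norms on $\Omega_*$ with nonnegative exponents reduce to norms on $\RR^n$ by an extension operator that is bounded on $L^\infty$ and on every $H^r$, $r\ge0$. For $-\frac12<r<0$ our dual spaces agree with the spaces of restrictions. In particular $\nabla:H^r(\Omega)\to H^{r-1}(\Omega)$ is bounded for $\frac12<r\le s+\frac12$.

\begin{lemma}\label{L:int}
If a linear operator maps $H^{r+\tau}$ to $H^{r'+\tau}$ for $\tau=-\delta$ and $\tau=2\delta$, then it maps $H^r_m$ to $H^{r'}_m$, with a bound independent of the weight.
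\end{lemma}

\begin{proof}
Let $K(t,f)$ be the $K$-functional of the pair $(H^{r-\delta},H^{r+2\delta})$. Then
\[
4^{j\delta}K(2^{-3j\delta},f)^2\approx\sum_k\min\{4^{-\delta(k-j)},4^{2\delta(k-j)}\}\,4^{kr}|P_kf|_0^2 .
\]
Multiply by $m_j^2$ and sum over $j\geq0$. Since $m_j\le m_k$ for $j\le k$ and $m_j\le2^{\delta(j-k)}m_k$ for $j\ge k$, the sum is comparable to $|f|_{r,m}^2$. The operator increases $K$-functionals by at most a constant factor.
\end{proof}

In the next lemma the functions live on $\G_*$ or $\Omega_*$, of dimension $d$, and $|\cdot|$ denotes the norms on either.

\begin{lemma}\label{L:prod}
If $r\le\min\{r_1,r_2\}$, $r_1+r_2>0$ and $r<r_1+r_2-\frac d2$, then $H^{r_1}\cdot H^{r_2}\subset H^r$. If $\rho>\frac d2$, then $H^\rho$ multiplies $H^r$ for $|r|\le\rho$. On $\Omega_*$,
\begin{equation}\label{E:tame}
\|fg\|_{s-1,m}\le C\big(\|f\|_{s-1}\|g\|_{s-1,m}+\|f\|_{s-1,m}\|g\|_{s-1}\big).
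\end{equation}
Let $\rho>\frac{d+1}2$ and $\frac12-\rho\le r\le\rho$, with $r\ge\delta$ in the case of $\Omega_*$. If $r\le\rho-\delta$ or $m\equiv1$, then
\begin{equation}\label{E:small}
|fg|_{r,m}\le C|f|_{L^\infty}|g|_{r,m}+C|f|_\rho|g|_{r-\delta}.
\end{equation}
\end{lemma}

\begin{proof}
The first two statements are the standard product rules \cite[Chapter 2]{BCD}. On $\Omega_*$ a factor with negative exponent is extended by zero. For the others use Bony's decomposition $fg=T_fg+T_gf+R(f,g)$. The operator $T_f$ has norm at most $C|f|_{L^\infty}$ on every $H^r_m$. In \eqref{E:tame} the remainder lies in $H^{2s-2-\frac n2}\subset H^{s-1+\delta}$. In \eqref{E:small} we have
\[
|T_gf+R(f,g)|_{r'}\le C|f|_\rho|g|_{r'-\gamma}\qquad\text{for }\tfrac12-\rho\le r'\le\rho .
\]
Take $r'=r+\delta$, or $r'=r$ if $m\equiv1$.
\end{proof}

\subsection{Dirichlet--Neumann operator}

\begin{lemma}\label{L:ell}
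Uniformly on $\Lambda^s(M)$, the following operators are bounded:
\begin{align*}
\Delta^{-1}&:H^r(\Omega)\to H^{r+2}(\Omega),&&-\tfrac12<r\le s-\tfrac32,\\
\CH&:H^r(\G)\to H^{r+\frac12}(\Omega),&&-\tfrac12\le r\le s,\\
\CB&:H^r(\Omega)\to H^{r+\frac12}(\G),&&-1\le r\le s-\tfrac32 .
\end{align*}
The operator $\CN_1:H^r(\G)\to H^{r-1}(\G)$ is an isomorphism for $2-s\le r\le s$, and
\begin{equation}\label{E:Nnorm}
|f|_r\approx|(1+\CN)^rf|_0,\qquad|r|\le s-1 .
\end{equation}
The map $U\mapsto a\circ\Phi_h\in C^0(\G_*)$ is continuous on the states in $X^s$.
\end{lemma}

\begin{proof}
The statements on $\Delta^{-1}$ and $\CN$, and the one on $\CH$ for $r\ge\frac12$, are proved in \cite[Section 6.2]{SZ1}. They hold uniformly for domains that are bounded in $H^s$ and close to a given one in $H^{s_0}$, $s_0>\frac{n+1}2$. By compactness, finitely many such neighborhoods cover the domains occurring in $\Lambda^s(M)$.

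The trace theorem gives the bound on $\CB$ for $0\le r\le s-\frac32$. Green's formula $\int_\G f\,\CB F\,dS=\int_\Omega f_\CH F\,dx$ then gives the cases $r=-1$ for $\CB$ and $r=-\frac12$ for $\CH$. The remaining cases follow by interpolation.

If $U_k\to U$, the pulled back pressures $p_{v_k,v_k}\circ\Phi_{h_k}$ are bounded in $H^{s+\frac12}$, hence precompact in $C^1$. Any limit point solves the limiting Dirichlet problem. This proves the continuity of $a$.
\end{proof}

\subsection{Elliptic estimates}

\begin{lemma}
The following estimates hold uniformly on $\Lambda^s(M)$ whenever their left sides are finite. With $k^{ij}$ as in the proof of Proposition~\ref{P:energy}, and $f$ supported in a coordinate patch,
\begin{equation}\label{E:hell}
|f|_{s,m}\le C\big(|k^{ij}\p_i\p_jf|_{s-2,m}+|f|_s\big).
\end{equation}
If $\nabla\cdot v=0$, then
\begin{equation}\label{E:vell}
\|v\|_{s,m}\le C\big(\|\omega\|_{s-1,m}+|N\cdot\Delta_\G v|_{s-\frac52,m}+\|v\|_s\big).
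\end{equation}
If $b$ is as in Section~3.3 and $(b-\ep^2\Delta_\G)f=f_1+\ep^2f_2$, then
\begin{equation}\label{E:semi}
|f|_{s-1}\le C\big(|f_1|_{s-1}+|f_2|_{s-3}+|f|_{s-1-\delta}\big).
\end{equation}
\end{lemma}

\begin{proof}
We freeze coefficients. The leading coefficients are bounded in $H^{s-1}(\G_*)$ or $H^{s-\frac12}(\Omega_*)$, hence in $C^{1/2}$. So their oscillation is uniformly small on small patches. After localization, \eqref{E:small} bounds the error made by freezing by a small multiple of the left side, plus the last term on the right. Commutators with the cutoffs are bounded by that last term too. So are the first order terms of $\Delta_\G v$, which lie in $H^{s-2}$. It remains to treat constant coefficients.

Estimate \eqref{E:hell} is then immediate by Fourier transform. For \eqref{E:semi}, write the equation in divergence form by multiplying by $\sqrt{\det g}$. The freezing error from $b$ is added to $f_1$, and the one from the metric is added to $f_2$. For constants $b_0>0$ and $g_0>0$ we then use
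\[
\frac{1+\ep^2(1+|\xi|^2)}{b_0+\ep^2g_0^{ij}\xi_i\xi_j}\le C,\qquad0\le\ep\le1 .
\]

For \eqref{E:vell}, a linear change of variables turns the frozen problem at a boundary point into the following one on a half space. We are given $\nabla\cdot v$ and $\omega$ in $H^{s-1}_m$, and $\Delta'v_n$ in $H^{s-\frac52}_m$ on the boundary, where $\Delta'$ is the tangential Laplacian. Then $\Delta v$ is controlled in $H^{s-2}_m$, and the trace of $v_n$ in $H^{s-\frac12}_m$. The Dirichlet problem gives $v_n\in H^s_m$. The other components solve Neumann problems, since $\p_nv_i-\p_iv_n$ is an entry of $\omega$. The solution operators of these problems for $1-\Delta$ are bounded for all exponents within $2\delta$ of $s$, so Lemma~\ref{L:int} gives the weighted bounds. On interior patches only the equation for $\Delta v$ is needed.
\end{proof}

\end{document}
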